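\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bx}{\bar x}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Variance Reduced Cutting Planes:\\ Distributed Convex Optimization at the Communication Cost of Averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We propose VRCG, a deterministic protocol with which $n$ machines minimize the average of their convex functions of $d$ variables to accuracy $\epsilon$, broadcasting $\cO((n+d)\,d\log(2d)\log(2/\epsilon))$ bits in total. It needs neither smoothness nor strong convexity. Earlier bounds for this class scale as $nd^2$. At high accuracy, even averaging $n$ vectors takes $\Omega(nd\log(1/\epsilon))$ bits. Our bound is therefore optimal up to a factor $\log(2d)$ whenever $n\ge d$, and up to a constant for every fixed $d$. The latter closes the gap between $\log(1/\epsilon)$ and $\log^2(1/\epsilon)$ left by Tsitsiklis and Luo in 1987. The same method minimizes a Lipschitz convex finite sum from $\cO((n+d)\,d\log(2/\epsilon))$ component values, which is near-optimal for $n\ge d$.
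\end{abstract}

\section{Introduction}

We ask how many bits $n$ machines must exchange to solve
\begin{equation}\label{eq:problem}
\min_{x\in X}\ F(x):=\frac1n\sum_{i=1}^n f_i(x),
\end{equation}
where $X\subset\R^d$ is a known convex body and the convex function $f_i$ is known only to machine $i$. We are interested in high accuracy, so the cost should depend on the target error $\epsilon$ only through $\log(1/\epsilon)$.

The question goes back to Tsitsiklis and Luo~\cite{TL}. For two machines they proved a lower bound of $\Omega(d\log(1/\epsilon))$ bits. They also gave a protocol with $\cO(d^2\log(1/\epsilon)\log(d/\epsilon))$ bits, based on the center of gravity method~\cite{Levin,Newman}. With $n$ machines, each of its $\cO(d\log(1/\epsilon))$ iterations collects $n$ subgradients, and the cost grows to $\cO(nd^2\log(1/\epsilon)\log(d/\epsilon))$.

The factor $n$ is easy to avoid when the machines hold constraints, because one violated constraint is already a cutting plane~\cite{VWW}. In a sum, however, the subgradient of one term excludes no point. Dong et al.~\cite{Dong} showed that $\tilde\cO(\sum_i d_i)$ subgradients suffice if $f_i$ depends on $d_i$ coordinates, and Ghadiri et al.~\cite{Ghadiri} obtained a protocol with $\tilde\cO(\sum_i d_i^2)$ bits. When all machines share all variables, these bounds are again $\tilde\cO(nd)$ subgradients and $\tilde\cO(nd^2)$ bits. We know of no better bound for general convex functions. Smaller costs are known for regression~\cite{VWW,Ghadiri} and for well-conditioned smooth problems~\cite{TL,KA,DIANA,ADIANA}, while the lower bounds with many machines scale as $nd$~\cite{KA}.

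Our starting point is an observation of Hanzely, Kovalev and Richt\'arik~\cite{HKR}. They give every term of a finite sum its own copy of $x$. The finite-sum method SAGA~\cite{SAGA} then becomes the coordinate method SEGA~\cite{SEGA} in $\R^{nd}$, constrained to the subspace on which the copies agree. Both methods store a control variate for each block and refresh only a few blocks at a time. The analysis of~\cite{HKR} is sharp because it counts the resulting error only inside this subspace, whose dimension is $d$ rather than $nd$.

\emph{Can a cutting plane method also run on mostly stale information?} We show that it can. Once the error of the control variates is measured on the consensus subspace, $\lceil n/d\rceil$ fresh subgradients per iteration are as good as all $n$.

\subsection{Contributions}

\noindent$\triangleright$ {\bf Variance reduced center of gravity.} We design a method, VRCG, that stops after $\cO(d\log(2/\epsilon))$ rounds. Each round uses one function value per machine and at most $\lceil n/d\rceil$ subgradients in total (Theorem~\ref{thm:rounds}).

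\smallskip\noindent$\triangleright$ {\bf Near-optimal communication.} Each of these subgradients can be compressed to $\cO(d\log(2d))$ bits, however small $\epsilon$ is. This gives a total of $\cO((n+d)d\log(2d)\log(2/\epsilon))$ bits (Theorem~\ref{thm:bits}). The bound improves on $nd^2$ by a factor of order $\min\{n,d\}$, up to logarithms. For $n\ge d$ and small $\epsilon$ it determines the communication complexity of~\eqref{eq:problem} within a factor $\cO(\log(2d))$ (Corollary~\ref{cor:tight}). For $n<d$, a gap of order $(d/n)\log(2d)$ remains.

\smallskip\noindent$\triangleright$ {\bf Derivative-free finite sums.} With access to function values only, VRCG needs $\cO((n+d)d\log(2/\epsilon))$ queries, and $nd/2$ queries are necessary (Theorem~\ref{thm:values}).

\subsection{Preliminaries}

\begin{assumption}\label{as:main}
The set $X\subset\R^d$ is compact and convex with nonempty interior. Each $f_i:X\to[0,1]$ is convex and continuous. The target accuracy satisfies $\epsilon\in(0,1)$.
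\end{assumption}

\begin{remark}
Each machine may add a constant to its function, so only the oscillation of $f_i$ matters. For example, $G$-Lipschitz functions on a set of diameter $D$ are covered after division by $GD$.
\end{remark}

We fix a minimizer $x^*$, write $F^*:=F(x^*)$, and call $x\in X$ an \emph{$\epsilon$-solution} if $F(x)-F^*\le\epsilon$. The norm $\|\cdot\|$ is Euclidean.

We use the standard \emph{blackboard model}. Machines write bits that everybody can read. The bits written so far determine who writes next and, at the end, the output. The cost is the worst-case number of bits, and local computation is free. For $n=2$ this is ordinary two-party communication. Upper bounds in this model also apply to the uplink traffic of a network with a broadcasting server.

We rely on one external result, a robust form of Gr\"unbaum's inequality.

\begin{proposition}[{\cite[Lemmas 5.4 and 5.5]{LV}}]\label{prop:grunbaum}
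Let $y$ have a log-concave density on $\R^d$, with mean zero and identity covariance. For every unit vector $e$ and $t\ge0$ we have $\mathbb P(\ip{e}{y}\ge t)\ge \exp(-1)-t$.
\end{proposition}

\section{Control variates for cutting planes}\label{sec:cv}

The blackboard stores a number $\beta>0$ and, for each machine, a model $m_i$ of $f_i$ that is a maximum of finitely many affine functions. Set
\[
\phi_i:=\frac\beta n f_i,\qquad v_i:=\frac\beta n m_i,\qquad V:=\sum_{i=1}^n v_i .
\]
Let $\pi$ be the probability measure on $X$ with density proportional to $e^{-V}$. It is log-concave. Its mean $\bx$ lies in the interior of $X$, and its covariance $\Sigma$ is positive definite. We use the whitened coordinates
\[
\xi(x):=\Sigma^{-1/2}(x-\bx).
\]
The \emph{control variate} of machine $i$ is the average tangent plane of its model, and $\sigma_i$ is its mean error:
\begin{equation}\label{eq:cv}
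h_i(x):=\E_{y\sim\pi}\big[v_i(y)+\ip{\nabla v_i(y)}{x-y}\big],\qquad
\sigma_i:=\E_{y\sim\pi}\big[v_i(y)-h_i(y)\big].
\end{equation}
The function $h_i$ is affine, and $h_i\le v_i$ by convexity. Hence $\sigma_i\ge0$. Everybody can compute $\pi,\bx,\Sigma,h_i$ and $\sigma_i$ from the blackboard.

The next lemma bounds the total error of all $n$ control variates independently of $n$.

\begin{lemma}\label{lem:budget}
We have $\sum_{i=1}^n\sigma_i\le d$ and $\sum_{i=1}^n h_i(\bx)\le \min_X V+d$.
\end{lemma}

\paragraph{Connection with SEGA and SAGA.} In the product space of~\cite{HKR}, the model is the separable function $\sum_i v_i(x_i)$. It is restricted to the range of the projection $\mathbf W=\frac1n\mathbf 1\mathbf 1^\top\otimes\mathbf I$, and the slopes of $h_1,\dots,h_n$ play the role of the gradient table. The number $d$ in Lemma~\ref{lem:budget} is the rank of $\mathbf W$. As in~\cite{HKR}, ignoring the subspace loses a factor $n$.

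\begin{example}
Let $X=[-1,1]^d$ and $v_i=t\|\cdot\|_1$ for all $i$, and let $t\to\infty$. If the copies $x_i$ were drawn independently from densities proportional to $e^{-v_i}$, every $\sigma_i$ would tend to $d$. Under $\pi$, every $\sigma_i$ tends to $d/n$, the trace of a diagonal block of $\mathbf W$.
\end{example}

\paragraph{Connection with other methods.} One lower model per term is used in MISO~\cite{MISO} and in bundle methods. Measures proportional to $e^{-V}$, and the inequality behind Lemma~\ref{lem:budget}, are familiar from simulated annealing~\cite{KV}. The method closest to ours is that of Dong et al.~\cite{Dong}. It also works in a product space and queries at the mean of such a measure, but it charges the cuts of term $i$ to a volume of dimension $d_i+1$. We charge all cuts to one $d$-dimensional integral. For quadratic models on $\R^d$, the numbers $\sigma_i$ would be block leverage scores, which~\cite{Ghadiri} uses for regression.

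\section{Variance reduced center of gravity}

Machine $i$ privately measures how stale its control variate is at the current center:
\[
u_i:=\phi_i(\bx)-h_i(\bx).
\]
It reports the excess of $u_i$ over $16\sigma_i$ in units of $d/n$. If fewer than $b:=\lceil n/d\rceil$ units are reported, the center is good enough for the current $\beta$. Otherwise the machines that own the first $b$ units refine their models. Algorithm~\ref{alg:vrcg} gives the details.

\begin{algorithm}[h]
\caption{Variance Reduced Center of Gravity (VRCG)}\label{alg:vrcg}
\begin{algorithmic}
\REQUIRE accuracy $\epsilon\in(0,1)$
\STATE Set $b=\lceil n/d\rceil$, $\beta=19d$, and $m_i\equiv0$ for all $i$
\LOOP
\STATE Compute $\bx,\Sigma,h_i,\sigma_i$ from the blackboard
\FOR{$i=1,\dots,n$}
\STATE Machine $i$ posts $z_i=\min\big\{\max\{0,\lfloor\frac nd(u_i-16\sigma_i)\rfloor\},\ b-\sum_{j<i}z_j\big\}$ in unary
\ENDFOR
\IF[quiet round]{$\sum_i z_i<b$}
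\STATE If $\beta\ge19d/\epsilon$, return $\bx$; otherwise set $\beta\leftarrow2\beta$
\ELSE[cutting round]
\STATE Each machine with $z_i\ge1$ posts an affine function $c_i$, called a cut
\STATE For these machines set $m_i\leftarrow\max\{m_i,\frac n\beta c_i\}$
\ENDIF
\ENDLOOP
\end{algorithmic}
\end{algorithm}

A cutting round has $\sum_i z_i=b$, so it involves at most $b$ machines. For each of them,
\begin{equation}\label{eq:tau}
u_i\ \ge\ \tau_i:=16\sigma_i+\frac{d z_i}{n}\ >\ 0,
\end{equation}
and $\tau_i$ is public.

A cut need not be a tangent plane, or even lie below $\phi_i$ on all of $X$. It has to be valid only on the small set
\[
K:=x^*+\frac{\epsilon}{38}\,(X-x^*),
\]
which appears in the analysis but not in the algorithm.

\begin{definition}\label{def:adm}
Write a cut as $c_i=h_i+\alpha+\ip{\gamma}{\xi}$ with $\alpha\in\R$ and $\gamma\in\R^d$. It is \emph{admissible} if
\[
\text{(a)}\quad c_i\le\phi_i\ \text{ on }K,\qquad\qquad
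\text{(b)}\quad \alpha+\tfrac1{10}\|\gamma\|\ge\tfrac34\tau_i .
\]
\end{definition}

Condition (b) asks that the cut be either deep or steep relative to the control variate.

\begin{theorem}\label{thm:rounds}
Let Assumption~\ref{as:main} hold and put $R:=480d$.
\begin{itemize}
\item[(i)] If all cuts before a given round were admissible, then in that round $v_i\le\phi_i$ on $K$ for all $i$, and $\|\xi\|\le R$ on $K$.
\item[(ii)] There is $N=\cO(d\log(2/\epsilon))$, depending only on $d$ and $\epsilon$, with the following property. If all cuts in the first $N$ rounds are admissible, then VRCG returns an $\epsilon$-solution within these rounds.
\end{itemize}
\end{theorem}

A tangent plane of $\phi_i$ at $\bx$ is admissible, since it has $\alpha=u_i\ge\tau_i$. As $bd\le n+d$, we obtain the next result.

\begin{corollary}
Under Assumption~\ref{as:main}, an $\epsilon$-solution can be found deterministically from $\cO(nd\log(2/\epsilon))$ component values and $\cO((n+d)\log(2/\epsilon))$ component subgradients.
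\end{corollary}

\section{Communication complexity of convex optimization}

\subsection{Upper bound}

Posting tangent planes to the final accuracy would cost a second factor $\log(1/\epsilon)$. As in~\cite{DIANA}, we transmit only the difference from the control variate. We also rescale this difference and express it in whitened coordinates.

Let $t_i$ be a tangent plane of $\phi_i$ at $\bx$, and write $t_i-h_i=u_i+\ip{s_i}{\xi}$. Machine $i$ forms
\[
(p,q):=\frac{(u_i,\,s_i)}{\max\{u_i,\|s_i\|/10\}}.
\]
It rounds $p$ down to a multiple $\hat p$ of $1/20$. It rounds each coordinate of $q$ toward zero to a multiple of $1/(20R\sqrt d)$, which gives $\hat q$. It posts $(\hat p,\hat q)$, and everybody decodes the cut
\begin{equation}\label{eq:cut}
c_i:=h_i+\tau_i\Big(\hat p-\frac1{20}+\ip{\hat q}{\xi}\Big).
\end{equation}

\begin{lemma}\label{lem:quant}
If all cuts of earlier rounds were admissible, then so is~\eqref{eq:cut}. It takes $\cO(d\log(2d))$ bits to post.
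\end{lemma}

This leads to our main result.

\begin{theorem}\label{thm:bits}
Let Assumption~\ref{as:main} hold. VRCG with the cuts~\eqref{eq:cut} is a deterministic blackboard protocol that returns an $\epsilon$-solution after writing
\[
\cO\Big((n+d)\,d\,\log(2d)\,\log\frac2\epsilon\Big)
\]
bits. The hidden constant is absolute.
\end{theorem}

\subsection{Lower bound}

The matching bound already holds for the problem of averaging $n$ vectors. Bounds of this type are due to~\cite{TL} for two machines and to~\cite{KA} for point-to-point networks. We include a short proof for the blackboard model.

\begin{proposition}\label{prop:lower}
Let $X$ be the unit ball. Suppose a randomized blackboard protocol finds an $\epsilon$-solution with probability at least $2/3$ whenever $f_i(x)=\frac14\|x-a_i\|^2$ with $a_i\in X$. Then its cost is at least $\frac{nd}{2}\log_2\frac{1}{9n^2\epsilon}$.
\end{proposition}

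These functions satisfy Assumption~\ref{as:main}. If $\epsilon\le(3n)^{-3}$, then $9n^2\le\epsilon^{-2/3}$, and the bound is at least $\frac16nd\log_2(1/\epsilon)$. Together with Theorem~\ref{thm:bits}, this gives the following.

\begin{corollary}\label{cor:tight}
Let $X$ be the unit ball and $\epsilon\le(3n)^{-3}$. Let $C$ be the deterministic or the randomized communication complexity of~\eqref{eq:problem} under Assumption~\ref{as:main}.
\begin{itemize}
\item[(i)] If $n\ge d$, then $\frac16\,nd\log_2\frac1\epsilon\le C\le \cO\big(nd\log(2d)\log\frac1\epsilon\big)$.
\item[(ii)] For every fixed $d$ we have $C=\Theta\big(n\log\frac1\epsilon\big)$, uniformly in $n$ and $\epsilon$.
\end{itemize}
\end{corollary}

\section{Connection between VRCG and derivative-free optimization}

Now suppose that a query $(i,x)$ returns only the number $f_i(x)$. A single convex function can be minimized with $\tilde\cO(d^2)$ values~\cite{Protasov,LSV}. Applying such a method to $F$ takes $\tilde\cO(nd^2)$ queries. VRCG needs only one value per term in each round, and its few cuts can be built from finite differences at a random point, as in~\cite{LSV}.

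\begin{theorem}\label{thm:values}
Let $X$ be the ball of radius $1/2$ around the origin. Let each $f_i$ be convex and $1$-Lipschitz on the unit ball, where it may be evaluated exactly.
\begin{itemize}
\item[(i)] For all $\epsilon,\delta\in(0,1)$, an $\epsilon$-solution can be found with probability at least $1-\delta$ from $\cO((n+d)\,d\log(2/\epsilon))$ queries.
\item[(ii)] If $\epsilon\le1/(900n^2d)$, every randomized algorithm with success probability at least $2/3$ makes more than $nd/2$ queries in the worst case.
\end{itemize}
\end{theorem}

\section{Implications}

\paragraph{Conditioning hardly affects the number of bits.} The instances in Proposition~\ref{prop:lower} are quadratics with condition number one, while Theorem~\ref{thm:bits} allows arbitrary convex functions. For $n\ge d$ and $\epsilon\le(3n)^{-3}$, any class between these two has the same blackboard complexity up to a factor $\cO(\log(2d))$. The polynomial dependence on the condition number in compressed gradient methods~\cite{DIANA,ADIANA} is thus not forced by the number of bits alone.

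\paragraph{What remains open.} For $n<d$ our bound is $\cO(d^2\log(2d)\log(2/\epsilon))$, the same as for two machines. We do not know whether the factor $d^2$ is necessary there. Without broadcast, forwarding every message multiplies our cost by $n$, so we do not settle the point-to-point model. Finally, VRCG uses exact moments of $\pi$. Our results count bits and queries, and we make no claim about running time.

\begin{thebibliography}{99}\small
\bibitem{SAGA} A. Defazio, F. Bach, S. Lacoste-Julien. SAGA: a fast incremental gradient method with support for non-strongly convex composite objectives. NIPS, 2014.
\bibitem{Dong} S. Dong, H. Jiang, Y. T. Lee, S. Padmanabhan, G. Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. NeurIPS, 2022. arXiv:2208.03811.
\bibitem{Ghadiri} M. Ghadiri, Y. T. Lee, S. Padmanabhan, W. Swartworth, D. P. Woodruff, G. Ye. Improving the bit complexity of communication for distributed convex optimization. STOC, 2024.
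\bibitem{HKR} F. Hanzely, D. Kovalev, P. Richt\'arik. Variance reduced coordinate descent with acceleration: new method with a surprising application to finite-sum problems. ICML, 2020. arXiv:2002.04670.
\bibitem{SEGA} F. Hanzely, K. Mishchenko, P. Richt\'arik. SEGA: variance reduction via gradient sketching. NeurIPS, 2018.
\bibitem{KV} A. T. Kalai, S. Vempala. Simulated annealing for convex optimization. Math. Oper. Res. 31, 2006.
\bibitem{KA} J. H. Korhonen, D. Alistarh. Towards tight communication lower bounds for distributed optimisation. NeurIPS, 2021.
\bibitem{LSV} Y. T. Lee, A. Sidford, S. Vempala. Efficient convex optimization with membership oracles. COLT, 2018.
\bibitem{Levin} A. Yu. Levin. On an algorithm for the minimization of convex functions. Soviet Math. Dokl. 6, 1965.
\bibitem{ADIANA} Z. Li, D. Kovalev, X. Qian, P. Richt\'arik. Acceleration for compressed gradient descent in distributed and federated optimization. ICML, 2020.
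\bibitem{LV} L. Lov\'asz, S. Vempala. The geometry of logconcave functions and sampling algorithms. Random Structures Algorithms 30, 2007.
\bibitem{MISO} J. Mairal. Incremental majorization-minimization optimization with application to large-scale machine learning. SIAM J. Optim. 25, 2015.
\bibitem{DIANA} K. Mishchenko, E. Gorbunov, M. Tak\'a\v c, P. Richt\'arik. Distributed learning with compressed gradient differences. arXiv:1901.09269, 2019.
\bibitem{Newman} D. J. Newman. Location of the maximum on unimodal surfaces. J. ACM 12, 1965.
\bibitem{Protasov} V. Yu. Protasov. Algorithms for approximate calculation of the minimum of a convex function from its values. Math. Notes 59, 1996.
\bibitem{TL} J. N. Tsitsiklis, Z.-Q. Luo. Communication complexity of convex optimization. J. Complexity 3, 1987.
\bibitem{VWW} S. Vempala, R. Wang, D. P. Woodruff. The communication complexity of optimization. SODA, 2020. arXiv:1906.05832.
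\end{thebibliography}

\appendix

\section{Missing lemmas and proofs: VRCG}

Throughout, $Z:=\int_Xe^{-V}$, and expectations are over $y\sim\pi$.

\subsection{Proof of Lemma~\ref{lem:budget}}

Fix $x\in X$ and $t\in[0,1)$. Since $(1-t)X+tx\subseteq X$, a change of variables gives
\[
\int_X e^{-V(y+t(x-y))}\,dy\le(1-t)^{-d}Z,
\]
with equality at $t=0$. The function $V$ is Lipschitz and differentiable almost everywhere. We may therefore compare right derivatives at $t=0$ by dominated convergence, and obtain
\begin{equation}\label{eq:virial}
\E\ip{\nabla V(y)}{y-x}\le d\qquad\text{for all }x\in X.
\end{equation}
As $h_i$ is affine, \eqref{eq:cv} gives $\sigma_i=\E v_i(y)-h_i(\bx)=\E\ip{\nabla v_i(y)}{y-\bx}$. Summing over $i$ and using~\eqref{eq:virial} with $x=\bx$ proves the first claim.

Next, $V(y)-V(x)\le\ip{\nabla V(y)}{y-x}$ by convexity. Taking $x$ to be a minimizer of $V$ on $X$ gives $\E V\le\min_XV+d$. The second claim follows from $\sum_ih_i(\bx)=\E V-\sum_i\sigma_i\le\E V$. \qed

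\subsection{Technical lemmas}

\begin{lemma}\label{lem:radius}
If $x\in X$ and $V(x)\le\min_XV+39d$, then $\|\xi(x)\|\le480d$.
\end{lemma}

\begin{proof}
We may assume $\xi(x)\ne0$. Put $e:=\xi(x)/\|\xi(x)\|$ and $t:=1/(120d)$. Under $\pi$, the variable $\ip{e}{\xi(y)}$ has mean $0$ and variance $1$. By Chebyshev's inequality, the set $S:=\{y\in X:\ip{e}{\xi(y)}\ge-2\}$ has $\pi(S)\ge3/4$.

Let $S':=(1-t)S+tx\subseteq X$. For $y\in X$, convexity gives
\[
V((1-t)y+tx)\le V(y)+t\big(V(x)-V(y)\big)\le V(y)+39dt.
\]
Hence
\[
\pi(S')\ge(1-t)^de^{-39dt}\,\pi(S)\ge(1-40dt)\cdot\tfrac34=\tfrac12 .
\]
On $S'$ we have $\ip{e}{\xi}\ge t\|\xi(x)\|-2$. If $t\|\xi(x)\|\ge4$, Chebyshev's inequality would give $\pi(S')\le1/4$. Thus $\|\xi(x)\|<4/t=480d$.
\end{proof}

\begin{lemma}\label{lem:quiet}
In a quiet round, $\beta F(\bx)\le\min_XV+19d$.
\end{lemma}

\begin{proof}
Since $\sum_iz_i<b$, the cap $b-\sum_{j<i}z_j$ was never attained. Therefore $u_i\le16\sigma_i+\frac dn(z_i+1)$ for all $i$. Also $\sum_iz_i\le b-1<n/d$. By Lemma~\ref{lem:budget},
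\[
\sum_iu_i\le16d+1+d\le18d,
\qquad
\beta F(\bx)=\sum_ih_i(\bx)+\sum_iu_i\le\min_XV+19d .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cutting}
Suppose that all cuts of a cutting round satisfy Definition~\ref{def:adm}(b). Let $V^+$ and $Z^+$ be the values of $V$ and $Z$ after the round. Then $Z^+\le e^{-1/40}Z$.
\end{lemma}

\begin{proof}
Fix $i$ with $z_i\ge1$ and write $c_i-h_i=\alpha+\ip{\gamma}{\xi}$. Apply Proposition~\ref{prop:grunbaum} to $\xi(y)$ with $t=1/10$. Together with (b), it gives
\[
\pi\big(c_i-h_i\ge\tfrac34\tau_i\big)\ge\pi\big(\ip{\gamma}{\xi}\ge\tfrac1{10}\|\gamma\|\big)\ge\tfrac14,
\]
where the last step is trivial if $\gamma=0$. The function $v_i-h_i$ is nonnegative with mean $\sigma_i\le\tau_i/16$. By Markov's inequality, $\pi(v_i-h_i>\tau_i/2)\le1/8$. Hence the set
\[
E_i:=\{c_i-v_i\ge\tau_i/4\}\qquad\text{has}\qquad\pi(E_i)\ge\tfrac18 .
\]
Since $b\ge n/d$, we have $\tau_i\ge dz_i/n\ge z_i/b$. Consequently,
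\[
V^+-V=\sum_{i:\,z_i\ge1}\max\{c_i-v_i,0\}\ \ge\ Y:=\frac14\sum_{i:\,z_i\ge1}\frac{z_i}{b}\,\mathbf 1_{E_i}.
\]
Because $\sum_iz_i=b$, we have $0\le Y\le1/4$ and $\E Y\ge1/32$. On this range $e^{-Y}\le1-\frac78Y$. Thus
\[
Z^+/Z\le\E e^{-Y}\le1-\tfrac7{256}\le e^{-1/40}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rounds}}

The parameter $\beta$ is doubled only when $\beta<19d/\epsilon$. So $\beta\le38d/\epsilon$ at all times, and there are at most $\ell:=\lceil\log_2(1/\epsilon)\rceil$ doublings.

\emph{Part (i).} We show that two properties are preserved as long as the cuts are admissible:
\begin{equation}\label{eq:inv}
m_i\le f_i\ \text{ on }K\text{ for all }i,
\qquad\qquad
\beta F^*-\min_XV\le38d .
\end{equation}
Both hold initially, since $m_i\equiv0\le f_i$, $F^*\le1$ and $\beta=19d$. A cutting round preserves the first by Definition~\ref{def:adm}(a). It preserves the second because $V$ can only increase. In a quiet round, Lemma~\ref{lem:quiet} and $F(\bx)\ge F^*$ give
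\begin{equation}\label{eq:quiet}
\beta F^*-\min_XV\le19d .
\end{equation}
Doubling $\beta$ leaves the models unchanged and doubles the left-hand side of~\eqref{eq:quiet}. So~\eqref{eq:inv} still holds.

By convexity and $0\le F\le1$, we have $F\le F^*+\epsilon/38$ on $K$. Combining this with~\eqref{eq:inv} and $\beta\le38d/\epsilon$ yields
\begin{equation}\label{eq:onK}
V(x)\le\beta F(x)\le\beta F^*+d\le\min_XV+39d\qquad\text{for all }x\in K.
\end{equation}
Lemma~\ref{lem:radius} now gives $\|\xi\|\le R$ on $K$.

\emph{Part (ii).} Consider the potential
\[
\Phi:=\ln\left(\frac1{\vol X}\int_Xe^{\beta F^*-V(x)}\,dx\right).
\]
It has four properties as long as the cuts are admissible.
\begin{itemize}
\item Initially, $\Phi=19dF^*\le19d$.
\item Each cutting round decreases $\Phi$ by at least $1/40$, by Lemma~\ref{lem:cutting}.
\item Each doubling multiplies the integrand by $e^{\beta F^*-V}$, which is at most $e^{19d}$ by~\eqref{eq:quiet}. So it increases $\Phi$ by at most $19d$.
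\item At all times $\Phi\ge-d-d\ln(38/\epsilon)$, by~\eqref{eq:onK} and $\vol K=(\epsilon/38)^d\vol X$.
\end{itemize}
Hence there are at most $40d\,(20+19\ell+\ln(38/\epsilon))$ cutting rounds. There are at most $\ell+1$ quiet rounds. Any integer $N$ exceeding the sum of these two bounds has the required property, and we may take $N=\cO(d\log(2/\epsilon))$.

Finally, $x^*\in K$, so~\eqref{eq:inv} gives $\min_XV\le V(x^*)\le\beta F^*$. The last round is quiet and has $\beta\ge19d/\epsilon$. By Lemma~\ref{lem:quiet}, $F(\bx)-F^*\le19d/\beta\le\epsilon$. \qed

\section{Missing lemmas and proofs: communication}

\subsection{Proof of Lemma~\ref{lem:quant}}

Let $\lambda:=\tau_i/\max\{u_i,\|s_i\|/10\}$. By~\eqref{eq:tau}, $\lambda\in(0,1]$ and $p>0$. By construction,
\[
\max\{p,\|q\|/10\}=1,\qquad p-\tfrac1{20}\le\hat p\le p,\qquad\|\hat q-q\|\le\tfrac1{20R}.
\]
By Theorem~\ref{thm:rounds}(i), on $K$ we have $\|\xi\|\le R$ and $h_i\le v_i\le\phi_i$. Also $t_i\le\phi_i$ on $X$. Hence, on $K$,
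\[
c_i\le h_i+\tau_i\big(p+\ip{q}{\xi}\big)=(1-\lambda)h_i+\lambda t_i\le\phi_i .
\]
This is condition (a). For (b), note that $\alpha=\tau_i(\hat p-\frac1{20})$ and $\gamma=\tau_i\hat q$. Thus
\[
\frac{\alpha+\|\gamma\|/10}{\tau_i}\ge p+\frac{\|q\|}{10}-\frac1{10}-\frac1{200R}\ge\frac9{10}-\frac1{200R}\ge\frac34 .
\]
The number $\hat p$ takes at most $21$ values. Each coordinate of $\hat q$ lies in $[-10,10]$, so it takes at most $400R\sqrt d+1=\cO(d^{3/2})$ values. Therefore $\cO(d\log(2d))$ bits suffice. \qed

\subsection{Proof of Theorem~\ref{thm:bits}}

By Lemma~\ref{lem:quant} and induction over the rounds, all cuts are admissible. By Theorem~\ref{thm:rounds}, VRCG returns an $\epsilon$-solution within $N=\cO(d\log(2/\epsilon))$ rounds.

In one round, machine $i$ writes $z_i$ ones followed by a zero, for a total of at most $n+b$ bits. The cuts take at most $b\cdot\cO(d\log(2d))$ bits. Since $bd\le n+d$, a round costs $\cO((n+d)\log(2d))$ bits. All other quantities, including the output, are functions of the blackboard. Multiplying by $N$ completes the proof. \qed

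\subsection{Proof of Proposition~\ref{prop:lower}}

Draw $a_1,\dots,a_n$ independently and uniformly from $X$, and let $\bar a$ be their average. Then $F(x)-F^*=\frac14\|x-\bar a\|^2$. So $x$ is an $\epsilon$-solution exactly when
\[
\Big\|nx-\sum_ia_i\Big\|\le r:=2n\sqrt\epsilon .
\]
Fixing the coins of a protocol of cost $C$, we obtain a deterministic protocol that succeeds with probability at least $2/3$ on this distribution. It has at most $2^C$ transcripts. The inputs that produce a given transcript $T$ form a product set $A_1\times\dots\times A_n$, on which the output is constant.

Let $p_i:=\mathbb P(a_i\in A_i)$ and $p_T:=\prod_ip_i$. Choose $j$ with the largest $p_j$, so that $p_j\ge p_T^{1/n}$. Once the output and all $a_i$ with $i\neq j$ are fixed, success confines $a_j$ to a ball of radius $r$. Such a ball has probability at most $r^d$. Hence
\[
\mathbb P(\text{transcript }T\text{ and success})\le r^d\prod_{i\ne j}p_i\le r^d\,p_T^{1-1/n}.
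\]
We sum over the transcripts with $p_T>0$. H\"older's inequality and $\sum_Tp_T=1$ give $\frac23\le r^d\,2^{C/n}$. Therefore
\[
C\ge nd\log_2\frac2{3r}=\frac{nd}2\log_2\frac1{9n^2\epsilon}. \qquad\qed
\]

\section{Missing proofs: derivative-free optimization}

\subsection{Proof of Theorem~\ref{thm:values}(i)}

After $n$ queries we may replace $f_i$ by $f_i-f_i(0)+\frac12$, so that Assumption~\ref{as:main} holds. We run VRCG for at most $N$ rounds. Computing all $u_i$ takes $n$ queries per round. To construct the cuts, set
\[
\omega:=\frac{\epsilon}{1000},\qquad r:=\frac{\omega}{\sqrt d},\qquad\zeta:=\frac{\delta}{bN},\qquad\eta:=\frac{\omega r\zeta}{d}.
\]
Draw $y$ uniformly from $\bx+[-r,r]^d$. With $d+1$ queries, all inside the unit ball, compute
\[
g_j:=\frac{f_i(y+\eta e_j)-f_i(y)}{\eta}\quad(1\le j\le d),\qquad
c_i(x):=\frac\beta n\big(f_i(y)+\ip{g}{x-y}-2\omega\big),
\]
where $e_j$ is the $j$-th coordinate vector.

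Almost surely, $f_i$ is differentiable at $y$ and at all $y+\eta e_j$. By convexity,
\[
0\le g_j-\partial_jf_i(y)\le\partial_jf_i(y+\eta e_j)-\partial_jf_i(y).
\]
Integrate the right-hand side over $y_j$, which ranges over an interval of length $2r$. Only two end pieces of length $\eta$ remain, and $|\partial_jf_i|\le1$. So its mean is at most $\eta/r$. It follows that $\E\|g-\nabla f_i(y)\|_1\le\omega\zeta$. By Markov's inequality, $\|g-\nabla f_i(y)\|\le\omega$ with probability at least $1-\zeta$, whatever happened before.

On this event the cut is admissible. For $x\in X$ we have $\|x-y\|\le2$, so
\[
c_i(x)\le\tfrac\beta n\big(f_i(y)+\ip{\nabla f_i(y)}{x-y}\big)\le\phi_i(x),
\]
which gives (a). Next, $\|\bx-y\|\le\omega$ and $\|g\|\le2$, so $c_i(\bx)\ge\phi_i(\bx)-5\omega\beta/n$. Since $\beta\le38d/\epsilon$, we have $5\omega\beta/n\le d/(4n)\le\tau_i/4$. Thus $\alpha\ge u_i-\tau_i/4\ge\frac34\tau_i$, which gives (b).

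There are at most $bN$ cuts, so all are admissible with probability at least $1-\delta$. Theorem~\ref{thm:rounds} then applies. The number of queries is at most $n+N(n+b(d+1))=\cO((n+d)d\log(2/\epsilon))$. \qed

\subsection{Proof of Theorem~\ref{thm:values}(ii)}

Let $f_i(x):=\frac14\|x\|^2-\frac12\ip{a_i}{x}$, with independent $a_i\sim\mathcal N(0,s^2\mathbf I)$ and $s^2:=1/(40nd)$. By Markov's inequality, $\sum_i\|a_i\|^2\le1/4$ with probability at least $9/10$. In that case every $f_i$ is $1$-Lipschitz on the unit ball, the average $\bar a$ lies in $X$, and $F(x)-F^*=\frac14\|x-\bar a\|^2$.

Suppose an algorithm succeeds with probability $2/3$ using at most $nd/2$ queries. We enforce this budget on all inputs. Its output $x$ then satisfies $\|x-\bar a\|\le2\sqrt\epsilon$ with probability at least $\frac9{10}\cdot\frac23=0.6$.

Each query reveals one linear measurement of one $a_i$. Given the coins and all answers, the $a_i$ are independent Gaussians with covariances $s^2\mathbf P_i$. Here $\mathbf P_i$ is the projection onto the orthogonal complement of the points at which $f_i$ was queried, so $\sum_i\tr\mathbf P_i\ge nd/2$. The conditional covariance of $\bar a$ therefore has trace at least $s^2d/(2n)$. In some direction its variance is at least $s^2/(2n)=1/(80n^2d)$. Bounding the Gaussian density in this direction gives
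\[
\mathbb P\big(\|x-\bar a\|\le2\sqrt\epsilon\big)\le4\sqrt\epsilon\,\sqrt{\frac{80n^2d}{2\pi}}<\frac12
\]
for $\epsilon\le1/(900n^2d)$. This is a contradiction. \qed

\end{document}
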